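\documentclass{amsart}
\usepackage{amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{remark}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbG}{\mathbb{G}}
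\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\Open}{\mathsf{Open}}
\newcommand{\Closed}{\mathsf{Closed}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Cyl}{\mathrm{Cyl}}
\newcommand{\cone}{\mathrm{cone}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\too}{\longrightarrow}

\begin{document}

\title[Secondary $K$-theory of open and singular spaces]{Secondary $K$-theory of open and of singular noncommutative spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The secondary Grothendieck ring is generated by the dg categories that are both smooth and proper. We prove that it does not survive the removal of either hypothesis. Over any field that is not algebraic over a finite field, the Grothendieck rings of smooth dg categories, of dg categories of finite type, and of proper dg categories with a generator are all zero. The collapse occurs already among the quotients, resp.\ the subcategories, of dg categories with a full exceptional collection, where the Eilenberg swindle is not available. The proof shows that a formal point has invertible class, and then constructs a finitely generated subcategory to which an autoequivalence adds exactly one formal point. As an application, open and singular noncommutative spaces have no Euler characteristic, and Bittner's theorem has no noncommutative analogue.
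\end{abstract}

\maketitle

\section{Introduction and statement of results}
The spaces of noncommutative algebraic geometry are the differential graded (=dg) categories over a base field $k$, taken up to Morita equivalence; see \S\ref{sec:dg}. A scheme $X$ is represented by the dg category $\perf(X)$ of its perfect complexes. Three finiteness conditions are in use. A dg category is {\em proper} if its Hom complexes have finite dimensional total cohomology, and {\em smooth} if its diagonal bimodule is perfect. Following To\"en--Vaqui\'e \cite{TV}, it is {\em of finite type} if it is a compact object of the Morita homotopy theory of dg categories. Smooth proper dg categories are of finite type \cite{Finitude}, and dg categories of finite type are smooth \cite{TV}. Singular projective varieties give proper dg categories with a generator, while open subsets of smooth projective varieties give dg categories of finite type.

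Given a class $\sS$ of dg categories, let $K_0(\sS)$ be the abelian group with one generator for each Morita equivalence class in $\sS$, and with one relation $[\cB]=[\cA]+[\cC]$ for each short exact sequence $0\to\cA\to\cB\to\cC\to0$ whose three terms lie in $\sS$.\footnote{We work in a fixed universe.} It is a commutative ring whenever $\sS$ contains $k$ and is stable under tensor products. For the class of smooth proper dg categories one obtains To\"en's {\em secondary Grothendieck ring} $K_0^{(2)}(k)$; see \cite[\S5.4]{Toen}. Tabuada \cite{Note} identified it with the ring of Bondal--Larsen--Lunts \cite{BLL}, and proved in \cite{Note,NoteII} that it contains the Brauer group of $k$. Motivic and higher variants are studied in \cite{HSS,Matsukawa}.

Some finiteness condition is needed. As recalled in \cite[\S1]{Note}, an Eilenberg swindle kills the Grothendieck ring of all dg categories. Asking for both smoothness and properness, however, leaves out every open space and every singular space. In commutative geometry nothing is lost in this way. By Bittner's theorem \cite{Bittner}, in characteristic zero an invariant of smooth projective varieties that respects blow-ups extends uniquely to an additive invariant of all varieties. One is thus led to ask whether secondary $K$-theory extends to dg categories of finite type, or to proper dg categories with a generator.

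Bittner's proof does not carry over. Efimov \cite{Efimov} found dg categories of finite type with no smooth compactification, and proper ones with no categorical resolution. One could still hope for a theory of those which do have a compactification or a resolution. The simplest of these are the following.

\begin{definition}\label{def:open}
Let $\cT$ be a proper dg category with a full exceptional collection, and $\cK\subseteq\cT$ a thick subcategory generated by one object. The dg categories of the form $\cT/\cK$ are called {\em open}, and those of the form $\cK$ are called {\em closed}. We write $\Open(k)$ and $\Closed(k)$ for these two classes.
\end{definition}

The model is $\cT=\perf(X)$, with $X$ a smooth projective toric surface, and $\cK=\perf_Z(X)$, the perfect complexes supported on a closed subset $Z$. In this case $\cT/\cK=\perf(X\setminus Z)$.

\begin{theorem}\label{thm:main}
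Let $k$ be a field that is not algebraic over a finite field.
\begin{itemize}
\item[(i)] The rings $K_0(\Open(k))$ and $K_0(\Closed(k))$ are zero.
\item[(ii)] Over $k$, and over every commutative $k$-algebra, the Grothendieck rings of smooth dg categories, of dg categories of finite type, and of proper dg categories with a generator are zero.
\end{itemize}
\end{theorem}

The proof turns on the class $\lambda$ of a {\em formal point}, defined in the two rings by
$$\lambda:=[\perf(\bbA^1)]-[\perf(\bbG_m)]\in K_0(\Open(k))\,,\qquad \lambda:=[\perf_0(\bbA^1)]\in K_0(\Closed(k))\,.$$
We show that $\lambda$ is invertible, and then that it is zero. The first step is a scissors calculus, valid over every field.

\begin{theorem}\label{thm:unit}
The relation $\lambda(2-\lambda)=1$ holds in $K_0(\Open(k))$ and in $K_0(\Closed(k))$.
\end{theorem}

The second step is a version of Hilbert's hotel with finitely many generators. It is the only place where we use the hypothesis on $k$, which says that $k^\times$ has an element of infinite order.

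\begin{theorem}\label{thm:hotel}
Assume that $k^\times$ has an element of infinite order. There exist a proper dg category $\cT$ with a full exceptional collection of length six, an autoequivalence $\sigma$ of $\cT$, a thick subcategory $\cK\subset\cT$ generated by one object, a rational point $x\in\bbP^1$, and a dg functor $\rho\colon\perf(\bbP^1)\to\cT$, such that:
\begin{itemize}
\item[(i)] The thick subcategory $\sigma(\cK)$ is generated by $\cK$ and $\rho(\cO_x)$.
\item[(ii)] For every $E'\in\perf(\bbP^1)$ and $E\in\perf_x(\bbP^1)$, the induced morphism
$$\Hom(E',E)\too\Hom_{\cT/\cK}(\rho E',\rho E)$$
is a quasi-isomorphism.
\end{itemize}
In particular, we have a short exact sequence $0\to\cK\to\sigma(\cK)\to\perf_x(\bbP^1)\to0$.
\end{theorem}

\begin{remark}[No swindle]
The classical argument for $1=0$ uses a dg category that is equivalent to its own product with $k$. No open or closed dg category has this property. Indeed, it would contain arbitrarily many pairwise orthogonal exceptional objects, each generating a direct factor. In the closed case these objects lie in $\cT$. In the open case they are $\cT$-modules with finite dimensional cohomology, and so again lie in $\cT$. But the length of an exceptional collection in $\cT$ is at most the rank of $K_0(\cT)$.
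\end{remark}

\begin{remark}[Related work]
The auxiliary categories behind Theorem \ref{thm:unit} are variants of the lax pullbacks used by Tamme \cite{Tamme} and Land--Tamme \cite{LT} to prove excision for localizing invariants. What we add is that they stay within the classes of Definition \ref{def:open}. The construction behind Theorem \ref{thm:hotel} is a compactified form of the Toeplitz extension of Pimsner--Voiculescu \cite{PV}. Algebras in which finitely many generators force infinitely many inversions occur in Bavula's work \cite{Bavula}. To the best of our knowledge, Theorems \ref{thm:main}--\ref{thm:hotel} are new.
\end{remark}

\begin{remark}[What is not proved]
We do not know whether Theorem \ref{thm:main} holds over finite fields or their algebraic extensions. Our proof uses short exact sequences that are not split, so it says nothing about the variant in which only semi-orthogonal decompositions give relations. By \cite[Thm.~1.1]{Note}, the two definitions agree in the smooth proper case. Finally, we do not compute $K_0^{(2)}(k)$ itself. In particular, we do not decide whether every phantom category has zero class in it.
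\end{remark}

\section{Applications}
In this section $k$ is a field that is not algebraic over a finite field. Call a function from a class of dg categories to an abelian group {\em additive} if it is Morita invariant and additive on short exact sequences. The Euler characteristic of Hochschild homology is an additive function on smooth proper dg categories, with value $1$ on $k$. Theorem \ref{thm:main} says that it cannot be extended.

\begin{corollary}[No Euler characteristic]\label{cor:Euler}
Every additive function on the open dg categories, or on the closed ones, is zero. The same holds for the three classes of Theorem \ref{thm:main}(ii). In particular, the canonical map from the non-zero ring $K_0^{(2)}(k)$ to the Grothendieck ring of dg categories of finite type is zero.
\end{corollary}

The noncommutative analogue of Bittner's theorem would assert that this last map is an isomorphism. Corollary \ref{cor:Euler} shows that it fails, and that the lack of compactifications is not the reason.

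The vanishing spreads to every class on which the open or the closed dg categories act.

\begin{corollary}\label{cor:module}
Let $R$ be a commutative $k$-algebra and $\sS$ a class of $R$-linear dg categories. If $\sS$ is stable under $\cA\otimes_k-$ for every open $\cA$, or for every closed $\cA$, then $K_0(\sS)=0$.
\end{corollary}
\begin{proof}
The tensor product over $k$ preserves short exact sequences in each variable. It therefore makes $K_0(\sS)$ a unital module over one of the rings of Theorem \ref{thm:main}(i).
\end{proof}

\begin{example}[Subcategories of varieties]
Let $\sS$ be the class of thick subcategories generated by one object in $\perf(X)$, where $X$ runs over the smooth projective varieties. By Orlov \cite[Thm.~5.8]{Orlov}, every proper dg category with a full exceptional collection embeds fully faithfully in some $\perf(X)$. Hence $\sS$ is stable under tensoring with closed dg categories, and $K_0(\sS)=0$. Over the complex numbers, compare this with the subclass formed by the categories $\perf_Z(X)$, on which the topological Euler characteristic of $Z$ is a non-zero additive function.
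\end{example}

\begin{example}[Phantoms]
Let $\cP$ be a non-zero smooth proper dg category whose noncommutative motive vanishes. The first examples are due to Gorchinskiy--Orlov \cite{GO}; see \cite{LS} for recent small ones. The dg categories of finite type with zero motive form a class that is stable under tensoring with open dg categories. Hence $[\cP]=0$ follows from finitely many short exact sequences all of whose terms are of finite type {\em and have zero motive}. The same is true with ``proper with a generator'' in place of ``of finite type''. An additive invariant that detects a phantom must therefore use both smoothness and properness.
\end{example}

In characteristic zero, any proof of Theorem \ref{thm:main} has to involve dg categories whose periodic cyclic homology $HP$ is infinite dimensional, since otherwise the Euler characteristic of $HP$ would survive. Ours are those of Theorem \ref{thm:hotel}.

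\begin{corollary}\label{cor:HP}
Assume that $k$ has characteristic zero, and let $\cK\subset\cT$ be as in Theorem \ref{thm:hotel}. Then $HP(\cK)$ and $HP(\cT/\cK)$ are infinite dimensional.
\end{corollary}
\begin{proof}
Periodic cyclic homology sends short exact sequences to triangles \cite{Keller}, and for smooth varieties it is $2$-periodic de Rham cohomology. The Euler characteristic of $HP(\perf_x(\bbP^1))$ is therefore $2-1=1$. If $HP(\cK)$ were finite dimensional, the short exact sequence of Theorem \ref{thm:hotel} would force this number to be zero. Since $HP(\cT)$ has dimension six, the claim for $\cT/\cK$ follows.
\end{proof}

A different source of infinite dimensionality is Leary's construction \cite{Leary} of groups of type $VF$ with infinitely many conjugacy classes of elements of finite order.

\section{Background on dg categories}\label{sec:dg}
We refer to \cite{ICM} for the basic theory. Every dg category $\cA$ is tacitly replaced by the dg category of its perfect modules, so that it is pretriangulated and idempotent complete. Functors, diagrams and (co)limits are understood in the homotopy coherent sense. Equivalently, one may work with $k$-linear stable $\infty$-categories \cite{Cohn}. We write $\Hom$ for the complex of morphisms, $\cD(\cA)$ for the enhanced derived category, and $\langle S\rangle$ for the thick subcategory generated by a set of objects $S$. A thick subcategory is {\em finitely generated} if it is generated by one object.

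\subsection*{Quotients}
Given a thick subcategory $\cI\subseteq\cA$, let $\cA/\cI$ be the idempotent completion of the dg quotient. A {\em short exact sequence} is a sequence equivalent to $\cI\to\cA\to\cA/\cI$. We use the following standard facts; see \cite{Drinfeld,ICM,Neeman}.
\begin{itemize}
\item[(Q1)] The category $\cD(\cA/\cI)$ is the right orthogonal $\cI^\perp\subseteq\cD(\cA)$. Every object $a$ fits into a unique triangle $a'\to a\to La$, with $a'$ in the localizing subcategory generated by $\cI$ and $La\in\cI^\perp$. We have $\Hom_{\cA/\cI}(b,a)=\Hom(b,La)$. The subcategory $\cI$ is determined by $\cI^\perp$.
\item[(Q2)] If $\cI\subseteq\cJ\subseteq\cA$, then $\cJ/\cI\to\cA/\cI\to\cA/\cJ$ is a short exact sequence.
\item[(Q3)] If a thick subcategory $\cB\subseteq\cA$ satisfies $\Hom(\cI,\cB)=0$ or $\Hom(\cB,\cI)=0$, then $\cB\to\cA/\cI$ is fully faithful.
\item[(Q4)] For every $y\in\cA/\cI$, the object $y\oplus y[1]$ comes from $\cA$.
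\item[(Q5)] The tensor product over $k$ preserves short exact sequences in each variable.
\end{itemize}

\subsection*{Supports}
Let $X$ be a smooth quasi-projective variety and $Z\subseteq X$ a closed subset. We use the following facts.
\begin{itemize}
\item[(S1)] We have $\perf(X)/\perf_Z(X)\simeq\perf(X\setminus Z)$. The category $\perf_Z(X)$ is finitely generated, and it generates the complexes with quasi-coherent cohomology supported on $Z$. It does not change when $X$ is replaced by an open neighbourhood of $Z$. See \cite{TT} and \cite[Thm.~6.8]{Rouquier}.
\item[(S2)] We have $\perf_Z(X)\otimes\perf_{Z'}(X')\simeq\perf_{Z\times Z'}(X\times X')$; see \cite{BV} and (Q5).
\item[(S3)] The subcategories $\perf_{Z_1}(X)$ and $\perf_{Z_2}(X)$ generate $\perf_{Z_1\cup Z_2}(X)$. This follows from the classification of thick tensor ideals in \cite{Thomason}.
\item[(S4)] Let $f\colon\widetilde X\to X$ be the blow-up of a surface at a rational point, with exceptional curve $E$. Then $f^*$ is fully faithful. Moreover, the cone of $f^*f_*M\to M$ lies in the subcategory generated by the exceptional object $\cO_E(-1)$, and this gives a semi-orthogonal decomposition of $\perf(\widetilde X)$; see \cite{Blowup}.
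\end{itemize}

\subsection*{Cylinders}
Given a dg functor $F\colon\cA\to\cB$, let $\Cyl(F)$ be the dg category of triples $w=(a,b,\phi\colon Fa\to b)$, with
\begin{equation}\label{eq:Hom}
\Hom(w,w')=\fib\big(\Hom(a,a')\oplus\Hom(b,b')\too\Hom(Fa,b')\big)\,.
\end{equation}
This is the gluing of $\cA$ and $\cB$ along the bimodule of $F$, in the sense of \cite{KL,Orlov}. Consider the functors
$$\iota a:=(a,0,0)\,,\qquad\gamma a:=(a,Fa,\id)\,,\qquad\jmath b:=(0,b,0)\,,\qquad\kappa w:=\cone(\phi)\,.$$
For $w=(a,b,\phi)$, formula \eqref{eq:Hom} gives
\begin{equation}\label{eq:adj}
\begin{aligned}
\Hom(\gamma a',w)&=\Hom(a',a)\,,&\qquad\Hom(w,\iota a')&=\Hom(a,a')\,,\\
\Hom(\jmath b',w)&=\Hom(b',b)\,,&\qquad\Hom(w,\jmath b')&=\Hom(\kappa w,b')\,.
\end{aligned}
\end{equation}
There are also natural triangles
\begin{equation}\label{eq:tri}
\jmath b\too w\too\iota a\,,\qquad\qquad\gamma a\too w\too\jmath\kappa w\,.
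\end{equation}
Thus $\iota$, $\gamma$ and $\jmath$ are fully faithful, and we have two split short exact sequences
\begin{equation}\label{eq:two}
\cB\stackrel{\jmath}{\too}\Cyl(F)\xrightarrow{\,w\mapsto a\,}\cA\,,\qquad\qquad\cA\stackrel{\gamma}{\too}\Cyl(F)\stackrel{\kappa}{\too}\cB\,.
\end{equation}
If $\cA$ and $\cB$ are proper and have full exceptional collections, then so does $\Cyl(F)$.

The category $\cD(\Cyl(F))$ consists of the same triples, but with $a\in\cD(\cA)$ and $b\in\cD(\cB)$, where $F$ is extended by colimits. Indeed, by \eqref{eq:adj} the objects $\gamma a$ and $\jmath b$, with $a\in\cA$ and $b\in\cB$, are compact generators of this category of triples. Formulas \eqref{eq:Hom}--\eqref{eq:tri} remain valid there.

\subsection*{Open and closed dg categories}
Let $(\cT,\cK)$ and $(\cT',\cK')$ be as in Definition \ref{def:open}. A dg functor $\cT/\cK\to\cT'/\cK'$ is called {\em compactifiable} if it is induced by a dg functor $\cT\to\cT'$ that sends $\cK$ into $\cK'$.

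\begin{lemma}\label{lem:closure}
The following hold.
\begin{itemize}
\item[(i)] The classes $\Open(k)$ and $\Closed(k)$ contain $k$, and are stable under tensor products and opposites.
\item[(ii)] The quotient of an open dg category by a finitely generated thick subcategory is open.
\item[(iii)] The cylinder of a compactifiable dg functor is open.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The dg categories $\cT\otimes\cT'$ and $\cT^\op$ are proper and have full exceptional collections. The subcategory $\cK\otimes\cK'\subseteq\cT\otimes\cT'$ is finitely generated. By (Q2) and (Q5), the dg category $(\cT/\cK)\otimes(\cT'/\cK')$ is the quotient of $\cT\otimes\cT'$ by the finitely generated subcategory $\langle\cK\otimes\cT',\cT\otimes\cK'\rangle$.

(ii) This follows from (Q2) and (Q4).

(iii) Let $F\colon\cT/\cK\to\cT'/\cK'$ be induced by $G\colon\cT\to\cT'$. By \eqref{eq:adj}, the right orthogonal of $\langle\gamma\cK,\jmath\cK'\rangle$ in $\cD(\Cyl(G))$ consists of the triples with $a\in\cK^\perp$ and $b\in\cK'^\perp$. For such $a$ and $b$ we have $\Hom(Ga,b)=\Hom(LGa,b)=\Hom(Fa,b)$, where $L$ is the localization onto $\cK'^\perp$. This orthogonal is therefore $\cD(\Cyl(F))$. By (Q1), we get $\Cyl(F)\simeq\Cyl(G)/\langle\gamma\cK,\jmath\cK'\rangle$.
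\end{proof}

\section{Proof of Theorem \ref{thm:unit}}
In this section $k$ is an arbitrary field.

\subsection*{The open case}
A short exact sequence $\cI\to\cA\to\cA/\cI$ with $\cA$ open does not by itself give a relation, because $\cI$ is usually not open. The next result is a substitute.

\begin{proposition}[Excision]\label{prop:excision}
Let $F\colon\cA\to\cB$ be a compactifiable dg functor between open dg categories, and $\cI\subseteq\cA$ a finitely generated thick subcategory. Assume that one of the following conditions holds:
\begin{itemize}
\item[(a)] $\Hom(i,a)\to\Hom(Fi,Fa)$ is a quasi-isomorphism for all $i\in\cI$ and $a\in\cA$;
\item[(b)] $\Hom(a,i)\to\Hom(Fa,Fi)$ is a quasi-isomorphism for all $i\in\cI$ and $a\in\cA$.
\end{itemize}
Then $[\cA]-[\cA/\cI]=[\cB]-[\cB/\langle F\cI\rangle]$ in $K_0(\Open(k))$.
\end{proposition}
\begin{proof}
Assume (a), and let $\cZ:=\Cyl(F)/\iota\cI$. By Lemma \ref{lem:closure}, the dg categories $\cZ$, $\cA/\cI$ and $\cB/\langle F\cI\rangle$ are open. By \eqref{eq:adj} we have $\Hom(\jmath\cB,\iota\cI)=0$. By \eqref{eq:Hom} and (a) we have
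$$\Hom(\iota i,\gamma a)=\fib\big(\Hom(i,a)\too\Hom(Fi,Fa)\big)=0\,.$$
Fact (Q3) then shows that both $\jmath\colon\cB\to\cZ$ and $\gamma\colon\cA\to\cZ$ are fully faithful.

We compute the two quotients using (Q2) and \eqref{eq:two}. The projection $w\mapsto a$ sends $\iota i$ to $i$, so $\cZ/\jmath\cB\simeq\cA/\cI$. The projection $\kappa$ sends $\iota i$ to $Fi[1]$, so $\cZ/\gamma\cA\simeq\cB/\langle F\cI\rangle$. Hence
$$[\cB]+[\cA/\cI]=[\cZ]=[\cA]+[\cB/\langle F\cI\rangle]\,.$$

Under (b), apply this argument to $F^\op$, and then apply the involution $(-)^\op$ of $K_0(\Open(k))$.
\end{proof}

Let $X$ be a smooth projective variety with a full exceptional collection. By (S1), the dg category $\perf(U)$ is open for every open subset $U\subseteq X$. We write $[U]$ for its class.

\begin{corollary}\label{cor:MV}
For open subsets $U,V\subseteq X$ we have $[U\cup V]+[U\cap V]=[U]+[V]$.
\end{corollary}
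\begin{proof}
The set $Z:=U\setminus V$ is closed in $U\cup V$ and contained in $U$. Let $F\colon\perf(U\cup V)\to\perf(U)$ be the restriction, which is induced by the identity of $\perf(X)$, and let $\cI:=\perf_Z(U\cup V)$. For $i\in\cI$, the internal Hom from $i$ to any perfect complex is supported on $Z$, so its derived global sections can be computed on $U$. Thus condition (a) of Proposition \ref{prop:excision} holds. By (S1), the two quotients are $\perf(V)$ and $\perf(U\cap V)$.
\end{proof}

Let $\ell:=[\bbA^1]$ and $g:=[\bbG_m]$, so that $\lambda=\ell-g$. Since $\bbP^1$ has a full exceptional collection of length two, Corollary \ref{cor:MV} applied to its standard covering gives
\begin{equation}\label{eq:P1}
2-\ell=[\bbP^1]-[\bbA^1]=\ell-g=\lambda\,.
\end{equation}

Now let $Y$ be the blow-up of $\bbA^2$ at the origin. It is an open subset of the blow-up of $\bbP^2$ at a point, which has a full exceptional collection. On the one hand, (S4) and (S2) give $[Y]=\ell^2+1$. On the other hand, $Y$ is covered by two copies of $\bbA^2$ that meet in $\bbG_m\times\bbA^1$. Corollary \ref{cor:MV} therefore gives $[Y]=2\ell^2-g\ell$. Comparing the two expressions, we obtain $\ell\lambda=1$. Together with \eqref{eq:P1}, this proves Theorem \ref{thm:unit} in $K_0(\Open(k))$.

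\subsection*{The closed case}
Let $X$ be a smooth projective variety with a full exceptional collection. For a closed subset $Z\subseteq X$, let $\{Z\}$ be the class of $\perf_Z(X)$ in $K_0(\Closed(k))$.

\begin{proposition}\label{prop:MV}
For closed subsets $Z_1,Z_2\subseteq X$ we have
$$\{Z_1\cup Z_2\}+\{Z_1\cap Z_2\}=\{Z_1\}+\{Z_2\}\,.$$
\end{proposition}
\begin{proof}
Let $Z:=Z_1\cap Z_2$. Inside the cylinder of the identity of $\perf(X)$, let $\cW$ be the full subcategory of the triples $(a,b,\phi)$ with $a$ supported on $Z_1$ and $b$ supported on $Z_2$. By \eqref{eq:adj} and \eqref{eq:tri}, it has a semi-orthogonal decomposition into $\iota\,\perf_{Z_1}(X)$ and $\jmath\,\perf_{Z_2}(X)$. Hence $\cW$ is closed, and $[\cW]=\{Z_1\}+\{Z_2\}$.

The category $\cW$ contains $\cI:=\gamma\,\perf_Z(X)$, and $\kappa$ induces a functor
\begin{equation}\label{eq:kappa}
\cW/\cI\too\perf_{Z_1\cup Z_2}(X)\,.
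\end{equation}
By (S3) its image generates the target. It remains to show that \eqref{eq:kappa} is fully faithful. By (Q2), we may compute morphisms in the quotient of the whole cylinder by $\cI$.

Let $w=(a,b,\phi)$ and $w'=(a',b',\phi')$ be objects of $\cW$. Let $j\colon X\setminus Z\to X$ be the inclusion, and consider the triangle $\Gamma a'\to a'\to j_*j^*a'$. Define $w''$ to be the cone of the composition
$$\gamma(\Gamma a')\too\gamma a'\too w'\,.$$
By (S1), the object $\gamma(\Gamma a')$ lies in the localizing subcategory generated by $\cI$. The first entry of $w''$ is $j_*j^*a'$, so $w''\in\cI^\perp$ by \eqref{eq:adj}. Fact (Q1) then gives $\Hom_{\cW/\cI}(w,w')=\Hom(w,w'')$.

Since $\kappa w''=\kappa w'$, the second triangle in \eqref{eq:tri} reads
$$\gamma(j_*j^*a')\too w''\too\jmath\kappa w'\,.$$
By \eqref{eq:Hom} we have
$$\Hom\big(w,\gamma(j_*j^*a')\big)=\Hom(b,j_*j^*a')=\Hom(j^*b,j^*a')\,.$$
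This vanishes, because $j^*b$ and $j^*a'$ have disjoint supports. Using \eqref{eq:adj}, we conclude that $\Hom(w,w'')=\Hom(w,\jmath\kappa w')=\Hom(\kappa w,\kappa w')$.
\end{proof}

Let $f\colon\widetilde X\to X$ be the blow-up of such a surface $X$ at a rational point, and let $Z\subseteq X$ be a closed subset that contains the point. If $M$ is supported on $f^{-1}(Z)$, then $f_*M$ is supported on $Z$. The decomposition (S4) therefore restricts to $\perf_{f^{-1}(Z)}(\widetilde X)$, and gives
\begin{equation}\label{eq:blowup}
\{f^{-1}(Z)\}=\{Z\}+1\,.
\end{equation}

Take $X=\bbP^1\times\bbP^1$ and $\Phi=\bbP^1\times\{0\}$, and blow up the point $(0,0)$. The preimage of $\Phi$ is the union of the exceptional curve $E$ and the strict transform $\Phi'$. These two curves meet in one torus-fixed point. Moreover, $\Phi'$ is itself the exceptional curve of a blow-up $\widetilde X\to\bbF_1$ at a torus-fixed point of the Hirzebruch surface $\bbF_1$. All three surfaces have full exceptional collections.

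A torus-fixed point has an open neighbourhood isomorphic to $\bbA^2$, so its class is $\lambda^2$ by (S1) and (S2). Similarly $\{\Phi\}=2\lambda$. Formula \eqref{eq:blowup} now gives
$$\{E\cup\Phi'\}=2\lambda+1\,,\qquad\{E\}=\{\Phi'\}=\lambda^2+1\,,\qquad\{E\cap\Phi'\}=\lambda^2\,.$$
By Proposition \ref{prop:MV}, we have $2\lambda+1+\lambda^2=2\lambda^2+2$, that is, $\lambda(2-\lambda)=1$. This completes the proof of Theorem \ref{thm:unit}.

\section{Proof of Theorem \ref{thm:hotel}}
Fix an element $q\in k^\times$ of infinite order. Let $\cC:=\perf(\bbP^1)$, and let $\sigma\colon\cC\to\cC$ be the push-forward along multiplication by $q$. For $n\in\bbZ$, let $r_n$ be the skyscraper sheaf at the point $x_n:=q^n$. These points are pairwise distinct, and $\sigma r_n=r_{n+1}$.

\subsection*{The ambient category}
Let $\cT$ be the cylinder of the dg functor
$$\cC\times\cC\too\cC\,,\qquad(M,P)\longmapsto M\oplus\sigma M\oplus P\,.$$
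It is proper and has a full exceptional collection of length $4+2$. An object of $\cD(\cT)$ is a tuple
$$X=(M,P,N;\ a\colon M\to N,\ b\colon\sigma M\to N,\ c\colon P\to N)\,,$$
with $M,P,N\in\cD(\cC)$. Applying $\sigma$ to all the entries defines an autoequivalence of $\cT$, which we also denote by $\sigma$.

For $E\in\cC$, consider the objects
$$\mu E:=\gamma(E,0)\,,\qquad\rho E:=\gamma(0,E)\,,\qquad\nu E:=\jmath E$$
of $\cT$. Their entries are $(E,0,E\oplus\sigma E)$, $(0,E,E)$ and $(0,0,E)$, respectively. By \eqref{eq:adj} we have
\begin{equation}\label{eq:corep}
\begin{gathered}
\Hom(\mu E,X)=\Hom(E,M)\,,\qquad\Hom(\rho E,X)=\Hom(E,P)\,,\\
\Hom(\nu E,X)=\Hom(E,N)\,.
\end{gathered}
\end{equation}

\subsection*{The boundary}
Define two dg functors $u,v\colon\cC\to\cT$ by
$$uE:=\cone\big(\nu E\too\mu E\big)\,,\qquad vE:=\cone\big(\nu(\sigma E)\too\mu E\oplus\rho(\sigma E)\big)\,.$$
On the third entry, the first map is $(\id,0)\colon E\to E\oplus\sigma E$, and the second is $(0,\id,\id)\colon\sigma E\to E\oplus\sigma E\oplus\sigma E$. Explicitly,
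\begin{equation}\label{eq:u}
uE=(E,0,\sigma E;\ 0,\id,0)\,.
\end{equation}
Under \eqref{eq:corep}, the two maps induce composition with $a$ and with $(b,c)$, respectively. Thus
\begin{align*}
\Hom(uE,X)&=\fib\big(\Hom(E,M)\xrightarrow{\ a\ }\Hom(E,N)\big)\,,\\
\Hom(vE,X)&=\fib\big(\Hom(\sigma E,\sigma M\oplus P)\xrightarrow{(b,c)}\Hom(\sigma E,N)\big)\,.
\end{align*}

Let $\partial\subset\cT$ be the thick subcategory generated by all the objects $uE$ and $vE$. It is finitely generated, because $\cC$ is generated by $\cO\oplus\cO(1)$. The preceding formulas show that $X\in\partial^\perp$ if and only if both $a$ and $(b,c)$ are invertible. In this case
\begin{equation}\label{eq:Toeplitz}
M\simeq\sigma M\oplus P\,.
\end{equation}

For $n\in\bbZ$, let $\cK_n:=\langle\partial,\mu r_n\rangle$. This subcategory is finitely generated, and
\begin{equation}\label{eq:Kperp}
\cK_n^\perp=\{X\in\partial^\perp\mid\Hom(r_n,M)=0\}\,.
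\end{equation}
We prove Theorem \ref{thm:hotel} with $\cK:=\cK_0$, with $x:=x_1$, and with the functor $\rho$ defined above.

\subsection*{Proof of item (i)}
The autoequivalence $\sigma$ preserves $\partial^\perp$. By \eqref{eq:Kperp}, it therefore sends $\cK_0^\perp$ onto $\cK_1^\perp$. Fact (Q1) gives $\sigma(\cK_0)=\cK_1$.

For $X\in\partial^\perp$, the equivalence \eqref{eq:Toeplitz} yields
$$\Hom(r_1,M)\simeq\Hom(r_1,\sigma M)\oplus\Hom(r_1,P)\simeq\Hom(r_0,M)\oplus\Hom(\rho r_1,X)\,.$$
Hence $\cK_1$ and $\langle\cK_0,\rho r_1\rangle$ have the same right orthogonal. By (Q1), they are equal.

\subsection*{Proof of item (ii)}
Given $E\in\cC$ and $0\le d\le\infty$, let $X_d$ be the object of $\cD(\cT)$ with entries
$$M=\bigoplus_{0\le j<d}\sigma^jE\,,\qquad P=E\,,\qquad N=\bigoplus_{0\le j<d+1}\sigma^jE\,.$$
The maps $a$, $b$, $c$ are the inclusions of the summands indexed by $0\le j<d$, by $1\le j<d+1$, and by $j=0$, respectively. The inclusions of summands give a sequence
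$$\rho E=X_0\too X_1\too X_2\too\cdots$$
with colimit $X_\infty$.

The cone of $X_d\to X_{d+1}$ has entries $(\sigma^dE,0,\sigma^{d+1}E)$. In it we have $b=\id$, and $a=0$ because $a$ maps the summand $\sigma^dE$ into the third entry of $X_d$. By \eqref{eq:u}, this cone is $u(\sigma^dE)$. Consequently, the cone of $\rho E\to X_\infty$ lies in the localizing subcategory generated by $\partial$. Moreover, $a$ and $(b,c)$ are invertible in $X_\infty$, so $X_\infty\in\partial^\perp$.

Assume now that $E$ is supported at $x_1$. Then $\sigma^jE$ is supported at $x_{j+1}$, which differs from $x_0$ for every $j\ge0$. Since $r_0$ is compact, we have
$$\Hom\Big(r_0,\bigoplus_{j\ge0}\sigma^jE\Big)=\bigoplus_{j\ge0}\Hom(r_0,\sigma^jE)=0\,.$$
By \eqref{eq:Kperp}, we obtain $X_\infty\in\cK_0^\perp$. Therefore $\rho E\to X_\infty$ is the localization of $\rho E$ with respect to $\cK_0$. This map is the identity on the second entry. Hence (Q1) and \eqref{eq:corep} give, for every $E'\in\cC$,
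$$\Hom_{\cT/\cK_0}(\rho E',\rho E)=\Hom(\rho E',X_\infty)=\Hom(E',E)\,,$$
and this identification is the one induced by $\rho$. This proves item (ii).

Finally, by (ii) the functor $\rho\colon\perf_x(\bbP^1)\to\cT/\cK$ is fully faithful. Its source is generated by $\cO_x$, so by (i) and (Q2) its image is $\sigma(\cK)/\cK$. This gives the short exact sequence, and completes the proof of Theorem \ref{thm:hotel}.

\begin{remark}[The underlying algebra]
The construction is modelled on the following computation, which is not used in the proof. Consider the algebra with generators $s,t,h$ and relations $ts=1$, $hs=qsh$ and $th=qht$. Here $h$ commutes with the idempotent $st$, and $t(1-h)s=1-qh$. Inverting the single element $1-h$ therefore inverts $1-q^nh$ for every $n\ge0$. Rescaling $h$ is an automorphism of the algebra, and it lengthens this infinite list by one term.
\end{remark}

\section{Proof of Theorem \ref{thm:main}}
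A field that is not algebraic over a finite field contains a unit of infinite order: take $2$ in characteristic zero, and a transcendental element otherwise. Thus Theorem \ref{thm:hotel} applies.

We first prove item (i). By Theorem \ref{thm:unit}, it suffices to show that $\lambda=0$ in both rings.

In the closed case, the three terms of the short exact sequence
$$0\too\cK\too\sigma(\cK)\too\perf_x(\bbP^1)\too0$$
are closed. The first two are equivalent, and the third has class $\lambda$ by (S1). Hence $\lambda=0$.

In the open case, let $F\colon\perf(\bbP^1)\to\cT/\cK$ be the compactifiable functor induced by $\rho$, and let $\cI:=\perf_x(\bbP^1)$. Item (ii) of Theorem \ref{thm:hotel} is condition (b) of Proposition \ref{prop:excision}. By item (i) of the same theorem, the quotient of $\cT/\cK$ by $\langle F\cI\rangle$ is $\cT/\sigma(\cK)$, and $\sigma$ identifies this with $\cT/\cK$. Using \eqref{eq:P1}, we obtain
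$$\lambda=[\bbP^1]-[\bbA^1]=[\cT/\cK]-[\cT/\sigma(\cK)]=0\,.$$

We now prove item (ii). A closed dg category is proper and has a generator. An open dg category is of finite type, and hence smooth. Indeed, $\cT$ is of finite type \cite{Finitude}, and finite type is preserved under quotients by one object \cite[\S2]{EfimovHFP}.

Let $R$ be a commutative $k$-algebra. Smoothness, finite type, and properness with a generator are each preserved by base change from $k$ to $R$, and by derived tensor products over $R$; for finite type, see \cite[\S4]{CT}. Consequently, the smooth $R$-linear dg categories and those of finite type are stable under tensoring with open dg categories, and the proper ones with a generator are stable under tensoring with closed dg categories. Corollary \ref{cor:module}, whose proof uses only item (i), now finishes the proof.

\end{document}
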